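\documentclass[12pt, a4paper]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumitem}
\usepackage[left=30mm, right=30mm, top=20mm, bottom=20mm]{geometry}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{rkintro}{Remark}
\newtheorem{expintro}{Example}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\inv}{^{-1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
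\newcommand{\pr}{\mathrm{pr}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\dist}{d}

\numberwithin{equation}{section}

\begin{document}

\title{Characters of minimal Kac--Moody groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A character of a group is an extreme point of the set of its normalized, conjugation invariant, positive definite functions. Characters classify the representations that generate a finite factor, and they control the stabilizers of probability measure preserving actions.

Many higher rank arithmetic groups are known to have only the obvious characters. Minimal Kac--Moody groups are their infinite-dimensional relatives.

We determine all characters of a minimal Kac--Moody group of irreducible indefinite type and rank at least three, over an arbitrary field: each is a homomorphism to the circle or vanishes outside the center. For countable fields with at least four elements, it follows that the central quotient has no nontrivial invariant random subgroups. The proof rests on the dynamics of the Weyl group on root groups and does not use property (T).
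\end{abstract}

\maketitle

\section{Introduction}

The unitary dual of a discrete group is usually too complicated to be described. As a substitute, E.~Thoma studied in \cite{Th64} the \emph{traces} of a group $G$, that is, the positive definite functions $\phi\colon G\to\CC$ that are constant on conjugacy classes and satisfy $\phi(1)=1$. They form a compact convex set, whose extreme points are the \emph{characters} of $G$. The indicator function of a normal subgroup is a trace. So is the function that assigns to $g$ the measure of its fixed point set in a probability measure preserving action. A classification of the characters is therefore a common strengthening of a normal subgroup theorem and of a freeness theorem in the style of Stuck and Zimmer \cite{SZ94}.

A.~Connes suggested that higher rank lattices should be \emph{character rigid}: each of their characters should come from a finite-dimensional representation or vanish outside the center. B.~Bekka proved this for $\SL_n(\ZZ)$, $n\geq 3$, in \cite{Be07}. Large classes of lattices in semisimple groups were then treated in \cite{PT16}, \cite{Pe14}, \cite{BoH21}, \cite{BBHP22} and \cite{DGGHL25}, dense commensurators of lattices in \cite{CP24}, and isotropic simple algebraic groups over infinite fields in \cite{Be20}. These works either exploit the structure of an ambient algebraic group, or first prove an amenability statement and then confront it with property (T). In a different direction, Dudko and Medynets \cite{DM14} used elements of small support to handle the Higman--Thompson groups.

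The minimal Kac--Moody groups of J.~Tits \cite{Ti87} are a natural test for character rigidity beyond the linear world. Over a large enough finite field, such a group is, up to its center, an irreducible lattice in a product of two totally disconnected locally compact groups. Building on work of Bader and Shalom \cite{BS06}, Caprace and R\'emy proved in \cite{CR09} that these lattices are simple when the Weyl group is irreducible, infinite and non-affine. Freeness theorems for lattices in products are available under hypotheses that include property (T), see \cite{Cr17}. However, many Kac--Moody lattices fail to have property (T), and over an infinite field the natural completions are not locally compact. We are not aware of any Kac--Moody group with such a Weyl group whose characters had been determined.

The purpose of this paper is to determine them in all cases. Let $A=(a_{ij})_{i,j\in I}$ be a generalized Cartan matrix, let $k$ be a field, and let $G=\mathfrak G_A(k)$ be the minimal Kac--Moody group of simply connected type, regarded as an abstract group. Write $Z$ for its center. For a homomorphism $\chi\colon Z\to S^1$, let $\chi^0\colon G\to\CC$ be its extension by zero.

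\begin{thmintro}\label{thm:main}
Assume that $A$ is indecomposable of indefinite type and that $|I|\geq 3$. Let $k$ be any field. Then the characters of $G=\mathfrak G_A(k)$ are precisely
\begin{enumerate}
\item the homomorphisms $G\to S^1$, and
\item the functions $\chi^0$, where $\chi\colon Z\to S^1$ is a homomorphism.
\end{enumerate}
\end{thmintro}

The proof is completed in \S\ref{subsection:proofA}. If $|k|\geq 4$ then $G$ is perfect, and (1) contributes only the constant function $1$.

\begin{expintro}
If $A$ is of type $E_{10}$, then $G$ is perfect for every $k$. Hence $G/Z$ has exactly two characters, whether $k$ is $\FF_2$, $\mathbb Q$ or $\CC$. The same conclusion holds if $|I|=3$, $a_{ij}=-2$ for all $i\neq j$, and $k=\FF_q$ with $q\geq4$. In this second case $G$ is a nontrivial amalgam of parabolic subgroups, so it does not have property (T).
\end{expintro}

\begin{rkintro}
Affine Kac--Moody groups over finite fields have non-abelian finite quotients, so Theorem~\ref{thm:main} fails for them. The assumption $|I|\geq3$ cannot be dropped either: if $|I|=2$ and $a_{12},a_{21}\leq-2$, then $\mathfrak G_A(\FF_2)$ has the same presentation as in the affine case $a_{12}=a_{21}=-2$. We prove nothing about rank two.
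\end{rkintro}

\begin{rkintro}
Applied to indicator functions, Theorem~\ref{thm:main} says that a non-central normal subgroup of $G$ contains $[G,G]$. Over large finite fields, this is the theorem of Caprace and R\'emy mentioned above. We need this special case for all fields as an intermediate step, and therefore include a proof (Corollary~\ref{cor:normal}).
\end{rkintro}

Theorem~\ref{thm:main} has two standard consequences. The first is operator algebraic superrigidity in the sense of \cite{Be07}. We write $L(\Lambda)$ for the von Neumann algebra of a group $\Lambda$.

\begin{corintro}\label{cor:superrigidity}
Let $G$ be as in Theorem~\ref{thm:main}, assume that $G$ is perfect, and set $\Lambda=G/Z$. Let $\pi$ be a homomorphism from $\Lambda$ to the unitary group of a finite factor $M\neq\CC$, whose image generates $M$. Then $\pi$ extends to an isomorphism $L(\Lambda)\to M$.
\end{corintro}

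The second concerns \emph{invariant random subgroups}, that is, conjugation invariant Borel probability measures on the space of subgroups.

\begin{corintro}\label{cor:IRS}
Let $\Lambda$ be as in Corollary~\ref{cor:superrigidity}, with $k$ finite or countable. In every measure preserving action of $\Lambda$ on a standard probability space, almost every stabilizer is $\{1\}$ or $\Lambda$. Consequently, every invariant random subgroup of $\Lambda$ is supported on $\{\{1\},\Lambda\}$.
\end{corintro}

Our starting point is the description by S.~Bischof and T.~Marquis \cite{BM25} of the nubs in maximal Kac--Moody groups over finite fields, which refines earlier results from \cite{BRR08} and \cite{Ma14}. Their key observation is that a straight element $w$ of the Weyl group $W$ sends every root to infinity, apart from an explicit set of periodic roots. If a non-periodic root contains the axis of $w$, its root group is therefore contracted by both $w$ and $w\inv$.

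Regard the real roots as half-spaces of $W$, and let $U_\alpha\leq G$ be the root group of $\alpha$. For a real root $\delta$, set
\[ X(\delta):=\la U_{-\alpha}\mid\alpha\subseteq\delta\ra\qquad\text{and}\qquad Y(\delta):=\la U_{\alpha}\mid\alpha\subseteq\delta\ra. \]
If $k$ is finite and $\delta$ contains no power of a Coxeter element $w$, then $X(\delta)$ lies in the nub of $w$ by \cite[Proposition~5.11]{BM25}. A character need not be continuous for the topology of a completion, so contraction cannot be applied to it directly. We replace convergence to $1$ by eventual commutation, in the following form.

\begin{thmintro}\label{thm:commute}
Let $G$ be as in Theorem~\ref{thm:main}. There are strictly decreasing sequences $(\xi_j)$ and $(\eta_j)$ of real roots such that, for every $g\in G$, the groups $gX(\xi_j)g\inv$ and $Y(\eta_j)$ commute for all large enough $j$.
\end{thmintro}

The point is that $g$ is arbitrary. The sequences are found by counting: $W$ has exponential growth, whereas a word has only polynomially many subwords of almost full length.

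\subsection*{Overview}

Section~\ref{section:prelim} collects what we need about characters, roots and Kac--Moody groups. In Section~\ref{section:nested} we start from the fact that a Coxeter element has no periodic root, and construct commuting families of root groups, as well as a free subsemigroup of $W$ adapted to them. In Section~\ref{section:conjugating} we study the conjugates of the groups $X(\delta)$ and prove Theorem~\ref{thm:commute}. Section~\ref{section:characters} contains the proofs of Theorem~\ref{thm:main} and of Corollaries~\ref{cor:superrigidity} and~\ref{cor:IRS}.

\section{Preliminaries}\label{section:prelim}

We use \cite{BH20} as a reference for characters, \cite{AB08} for Coxeter groups and buildings, and \cite{Ma18} for Kac--Moody groups. Our convention is $[g,h]=ghg\inv h\inv$.

\subsection{Characters}\label{subsection:characters}

Let $\phi$ be a trace on a group $G$. There is a Hilbert space $\mc H$, topologically spanned by unit vectors $\widehat g$ ($g\in G$), with $\la\widehat g,\widehat h\ra=\phi(h\inv g)$. Left and right translations induce unitary operators on $\mc H$. In particular, we have unitary representations $\lambda$ and $\sigma$ given by
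\[ \lambda(x)\widehat g=\widehat{xg}\qquad\text{and}\qquad\sigma(x)\widehat g=\widehat{xgx\inv}. \]
For $H\leq G$, let $P_H$ be the orthogonal projection onto the space of $\sigma(H)$-fixed vectors. Recall that $P_H\zeta$ is the vector of least norm in the closed convex hull of $\sigma(H)\zeta$.

The trace $\phi$ is a character if and only if $M=\lambda(G)''$ is a factor (see \cite[Chapter~11]{BH20}). In that case,
\begin{equation}\label{eq:factor}
\text{every $\sigma(G)$-fixed vector is a multiple of $\widehat 1$.}
\end{equation}
Indeed, the image of the unit ball of $M$ under $m\mapsto m\widehat1$ is closed and convex, so $P_G\widehat g=m\widehat1$ for some $m\in M$. As $\widehat1$ is separating for $M$, the element $m$ is central, hence scalar.

\subsection{Roots}

From now on, $A$ is as in Theorem~\ref{thm:main}. Its Weyl group $(W,S)$ is then irreducible, infinite and non-affine. Let $\ell$ be its length function.

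By a \emph{root} we always mean a real root. We identify a root $\alpha$ with the half-space $\{x\in W\mid x\inv\alpha>0\}$. Thus $-\alpha$ is the complement of $\alpha$, and roots are convex with respect to minimal galleries. The reflection $r_\alpha$ exchanges $\alpha$ and $-\alpha$, and acts linearly by $r_\alpha\beta=\beta-\la\beta,\alpha^\vee\ra\alpha$. The number of roots containing $x$ but not $y$ is $\ell(x\inv y)$. We say that $\alpha$ \emph{cuts} a subset of $W$ if this subset meets both $\alpha$ and $-\alpha$. For roots $\gamma$ and $\rho$ we have
\begin{equation}\label{eq:positive}
\gamma\subseteq\rho\implies\la\gamma,\rho^\vee\ra\geq1.
\end{equation}
Otherwise $r_\rho\gamma=\gamma+m\rho$ with $m\geq0$, so that $r_\rho\gamma\supseteq\gamma\cap\rho=\gamma$, whereas $r_\rho\gamma\subseteq-\rho$.

We need two facts that distinguish $W$ from an affine Weyl group.

\begin{theorem}[{\cite[Theorem~14]{CR09}}]\label{thm:triple}
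If $\alpha$ and $\beta$ are disjoint roots with $\beta\neq-\alpha$, then some root is disjoint from both.
\end{theorem}

\begin{theorem}[{\cite[Lemma~5.7]{BM25}}]\label{thm:aperiodic}
If $w$ is a Coxeter element of $W$, then $w^n\alpha\neq\alpha$ for every root $\alpha$ and every $n\geq1$.
\end{theorem}

The cited lemma describes the periodic roots of any straight and standard element. There are none for a Coxeter element, because it has full support and normalizes no nontrivial spherical parabolic subgroup (\cite[Theorem~C]{Ma23}, see \cite[Example~1]{BM25}).

A \emph{subproduct} of a word $\mathbf s$ in $S$ is an element of $W$ represented by a word obtained from $\mathbf s$ by deleting letters (possibly none, possibly all). Counting the deleted positions gives the following.

\begin{lemma}\label{lemma:count}
A word with at most $r$ letters has at most $(r+1)^e$ subproducts $z$ with $\ell(z)\geq r-e$. \qed
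\end{lemma}

\subsection{Kac--Moody groups and their buildings}

The group $G=\mathfrak G_A(k)$ is generated by its root groups $U_\alpha\cong(k,+)$. It has subgroups $T\trianglelefteq N$ with $N/T=W$, and we write $\widetilde x$ for any lift to $N$ of $x\in W$. For $x\in W$, put
\[ B_x^{\pm}:=T\la U_{\pm\alpha}\mid x\in\alpha\ra. \]
The group $G$ acts on two buildings $\mc B_\pm=G/B_1^\pm$ of type $(W,S)$, and both actions have kernel $Z$. We denote the base chambers by $c_\pm$ and the gallery distance by $\dist$. The stabilizer of the chamber $xc_\pm$ is $B_x^\pm$. The following properties are standard, see \cite[Chapter~8]{AB08} and \cite[Chapter~7 and Appendix~B]{Ma18}.

\begin{enumerate}[label=(KM\arabic*)]
\item We have $\widetilde xU_\alpha\widetilde x\inv=U_{x\alpha}$, and $r_\alpha$ has a lift in $U_\alpha U_{-\alpha}U_\alpha$.
\item If $\gamma\subsetneq\beta$ and no $i\gamma+j\beta$ with integers $i,j\geq1$ is a root, then $[U_\gamma,U_\beta]=1$.
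\item For $x,y\in W$, the double cosets $B_x^+\widetilde nB_y^-$ ($n\in W$) are pairwise disjoint, and $B_x^+\cap B_y^-=\la U_\alpha\mid x\in\alpha,\ y\notin\alpha\ra\, T$.
\item A nontrivial element of $U_{\pm\alpha}$ fixes $xc_\pm$ if and only if $x\in\alpha$. If $s\in S$, $x\in\alpha$ and $xs\notin\alpha$, then $U_{\pm\alpha}$ is transitive on the chambers other than $xc_\pm$ in the $s$-panel of $xc_\pm$.
\item The group $\la U_\alpha\mid x\in\alpha,\ 1\notin\alpha\ra$ is transitive on the chambers of $\mc B_-$ at Weyl distance $x$ from $c_-$.
\end{enumerate}

Note that $X(-\beta)=\la U_\alpha\mid\alpha\supseteq\beta\ra$ and $Y(-\beta)=\la U_{-\alpha}\mid\alpha\supseteq\beta\ra$.

\section{Deeply nested roots}\label{section:nested}

\subsection{Walls and the axis of a Coxeter element}

Pairs of half-spaces as in part (1) of the next lemma are called \emph{strongly separated} in the theory of cube complexes, see \cite{BC12} and \cite{CS11}.

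\begin{lemma}\label{lemma:separated}
\begin{enumerate}
\item There are roots $\gamma\subsetneq\beta$ such that no root cuts both $\gamma$ and $-\beta$.
\item Given finitely many roots, there is a root that is cut by none of them.
\end{enumerate}
\end{lemma}
\begin{proof}
We work in the Davis complex of $(W,S)$. This is a proper $\mathrm{CAT}(0)$ space in which walls and half-spaces are convex and each ball meets finitely many walls. Let $w$ be a Coxeter element, $\mc L\cong\RR$ an axis of $w$ oriented in the direction of translation, $o\in\mc L$, and $\pr$ the nearest point projection to $\mc L$. As $w$ lies in no proper parabolic subgroup, it is a rank one isometry (\cite[Proposition~4.5]{CF10}). By \cite[Theorem~5.4 and Corollary~3.4]{BF09}, there is thus a constant $D$ such that every geodesic segment whose projection has length at least $D$ comes within distance $D$ of $\mc L$.

We claim that the intervals $\pr(m)$, where $m$ is a wall, have uniformly bounded length. Suppose that $\pr(m)$ is longer than $D$. Each closed subinterval of length $D$ is the projection of a geodesic segment in $m$, so $m$ comes within $2D$ of every point of $\pr(m)$. Hence $w^{-i}m$ meets the closed ball of radius $2D$ about $o$ whenever $w^io\in\pr(m)$. The walls $w^{-i}m$ are pairwise distinct by Theorem~\ref{thm:aperiodic}. This bounds the number of such $i$ independently of $m$, and proves the claim.

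Fix a wall $m$. The points of $\mc L$ below $\pr(m)$ all lie on one side of $m$. Let $\alpha^+$ be the half-space on the other side. Then $\pr(\alpha^+)$ is bounded below, because $\pr$ is constant on the segment joining a point to its projection. In the same way, there is a half-space $\alpha^-$ with $\pr(\alpha^-)$ bounded above. By the claim, (1) holds for $\gamma=w^n\alpha^+$ and $\beta=-\alpha^-$ when $n$ is large. Any given wall misses $w^n\alpha^+$ for large $n$, whence (2).
\end{proof}

\begin{lemma}\label{lemma:roots}
Let $\alpha$ and $\beta$ be roots.
\begin{enumerate}
\item If $\alpha\cap\beta$ is nonempty, it contains a root.
\item There is a root $\mu\subseteq\beta$ that contains $r_\mu\alpha$ or $-r_\mu\alpha$.
\item The root $\beta$ contains two disjoint roots, and $t\alpha\subsetneq\beta$ for some $t\in W$.
\item If $1\neq n\in W$, there is $t\in W$ with $1\notin t\alpha$ and $nt\alpha\cap t\alpha=\varnothing$.
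\end{enumerate}
\end{lemma}
\begin{proof}
(1) This is clear if one of $\alpha,\beta$ contains the other, and it follows from Theorem~\ref{thm:triple} if $-\alpha$ and $-\beta$ are disjoint. In the remaining case all four sets $\pm\alpha\cap\pm\beta$ are nonempty, so $W'=\la r_\alpha,r_\beta\ra$ is finite. The walls of the reflections of $W'$ divide $W$ into regions that are permuted transitively by $W'$, and $\alpha\cap\beta$ is a union of regions. By Lemma~\ref{lemma:separated}(2), one region contains a root. Hence they all do.

(2) By (1), there is a root $\mu\subseteq\beta$ disjoint from $\epsilon\alpha$ for some sign $\epsilon$. Then $r_\mu(\epsilon\alpha)\subseteq\mu$.

(3) By (2), every root has a $W$-translate inside any given root, since $-r_\mu\alpha=r_\mu r_\alpha\alpha$. Take roots $\gamma\subsetneq\gamma'$. By (1), the root $\gamma'$ contains a root disjoint from $\gamma$. Translating $\gamma'$ into $\beta$ yields two disjoint roots in $\beta$. Now translate $\alpha$ into one of them.

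(4) Let $\mu$ be a root containing $n\inv$ but not $1$. The set $\mu\cap n\inv(-\mu)$ contains $n\inv$, hence it contains some $t\alpha$ by (1) and (3).
\end{proof}

\subsection{Commuting root groups}

\begin{definition}\label{def:deep}
For roots $\gamma\subsetneq\beta$, we write $\gamma\Subset\beta$ if no root cuts both $\gamma$ and $-\beta$, and if moreover
\[ [X(\gamma),Y(-\beta)]=[Y(\gamma),X(-\beta)]=1. \]
\end{definition}

This relation is $W$-invariant, and $\gamma'\subseteq\gamma\Subset\beta\subseteq\beta'$ implies $\gamma'\Subset\beta'$.

\begin{proposition}\label{prop:deep}
For every root $\beta$ there is a root $\gamma\Subset\beta$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lemma:roots}(3), it is enough to find one pair $\gamma_0\Subset\beta_0$.

We first show that every root $\gamma_1$ contains a root $\gamma_0$ such that
\begin{equation}\label{eq:two}
\la\gamma,\rho^\vee\ra\geq2\quad\text{for all roots $\gamma\subseteq\gamma_0$ and $\rho\supseteq\gamma_1$.}
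\end{equation}
Choose disjoint roots $\mu,\nu\subseteq\gamma_1$ and set $\gamma_0:=r_\mu\nu\subseteq\mu$. For $\gamma\subseteq\gamma_0$, we have $\gamma=r_\mu\gamma+\la\gamma,\mu^\vee\ra\mu$, and both $r_\mu\gamma$ and $\mu$ are contained in $\gamma_1$. So (\ref{eq:two}) follows from (\ref{eq:positive}).

Now take $\gamma_1\subsetneq\beta_1$ as in Lemma~\ref{lemma:separated}(1), and $\gamma_0\subseteq\gamma_1$ as in (\ref{eq:two}). The same construction applied to $-\beta_1$ gives a root $\beta_0\supseteq\beta_1$ such that
\begin{equation}\label{eq:twobis}
\la\beta,\rho^\vee\ra\geq2\quad\text{for all roots $\beta\supseteq\beta_0$ and $\rho\subseteq\beta_1$.}
\end{equation}
Let $\gamma\subseteq\gamma_0$ and $\beta\supseteq\beta_0$ be roots, and suppose that $\rho=i\gamma+j\beta$ is a root for some $i,j\geq1$. Then $\gamma\subseteq\rho\subseteq\beta$. As $2=i\la\gamma,\rho^\vee\ra+j\la\beta,\rho^\vee\ra$, both pairings equal $1$, by (\ref{eq:positive}) applied to $\gamma\subseteq\rho$ and to $-\beta\subseteq-\rho$. Hence $\rho\not\supseteq\gamma_1$ and $\rho\not\subseteq\beta_1$ by (\ref{eq:two}) and (\ref{eq:twobis}). This means that $\rho$ cuts both $\gamma_1$ and $-\beta_1$, which is impossible. By (KM2), we get $[U_\gamma,U_\beta]=[U_{-\gamma},U_{-\beta}]=1$. Thus $\gamma_0\Subset\beta_0$.
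\end{proof}

By contrast, $X(\delta)$ and $Y(\delta)$ together generate $G$, in a way that is uniform in $\delta$.

\begin{lemma}\label{lemma:seven}
Let $\delta$ be a root. Every element of every root group is a product of seven elements of $X(\delta)\cup Y(\delta)$.
\end{lemma}
\begin{proof}
Let $\alpha$ be a root. By Lemma~\ref{lemma:roots}(2), there is a root $\mu\subseteq\delta$ such that $U_{r_\mu\alpha}$ lies in $X(\delta)$ or in $Y(\delta)$. By (KM1), this group is conjugate to $U_\alpha$ by an element of $U_\mu U_{-\mu}U_\mu$.
\end{proof}

\subsection{A free subsemigroup of the Weyl group}

\begin{lemma}\label{lemma:gate}
There are roots $\omega'\Subset\omega$ with $1\in\omega\setminus\omega'$ such that every root in
\[ \Psi:=\{\alpha\mid 1\in\alpha\text{ and }-\omega\not\subseteq\alpha\} \]
contains $\omega'$. In particular,
\begin{equation}\label{eq:additive}
\ell(x\inv y)=\ell(x)+\ell(y)\quad\text{for all $x\notin\omega$ and $y\in\omega'$.}
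\end{equation}
\end{lemma}
\begin{proof}
Choose roots $\omega'\Subset\mu\Subset\omega$ and a minimal gallery from a chamber of $-\omega$ to a chamber of $\omega'$. After a translation, we may assume that this gallery enters $\mu$ by a step from some $s\in S$ to $1$. Then $\mu$ is the only root containing $1$ but not $s$, so $1\in\omega\setminus\omega'$.

Let $\alpha\in\Psi\setminus\{\mu\}$. Then $s\in\alpha$, while $\alpha$ misses a chamber of $-\omega\subseteq-\mu$. So $\alpha$ cuts $-\mu$, and therefore does not cut $\omega'$. Suppose that $\alpha$ is disjoint from $\omega'$. Then $\alpha$ cuts $\mu$, so it does not cut $-\omega$, and is thus disjoint from $-\omega$. The convex set $-\alpha$ now contains both ends of our gallery, but not $1$, a contradiction. Hence $\alpha\supseteq\omega'$.

For $x$ and $y$ as in (\ref{eq:additive}), no root contains $1$ and misses both $x$ and $y$. Counting separating walls gives the formula.
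\end{proof}

We fix $\omega$, $\omega'$ and $\Psi$ for the rest of the paper.

\begin{lemma}\label{lemma:semigroup}
There are an integer $L\geq1$ and sets $\mc W_m\subseteq W$ of cardinality $2^m$ ($m\geq1$) with the following properties.
\begin{enumerate}
\item The roots $v\omega$ ($v\in\mc W_m$) are pairwise disjoint and contained in $\omega'$.
\item The roots $v\inv(-\omega)$ ($v\in\mc W_m$) are pairwise disjoint.
\item If $v\in\mc W_m$, then $\ell(v)=mL$, and $\ell(z)\geq(m-1)L$ for all $z\in v\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose disjoint roots $\mu_1,\mu_2\subseteq\omega'$ and disjoint roots $\nu_1,\nu_2\subseteq-\omega$. The elements $q_i:=r_{\mu_i}r_{\nu_i}$ satisfy $q_i\omega\subseteq\mu_i$ and $q_i\inv(-\omega)\subseteq\nu_i$. If $v$ is a nonempty product of $q_1$'s and $q_2$'s, then $v\omega\subseteq\omega'$. Hence $v\in\omega'$ and $v\inv\notin\omega$, so (\ref{eq:additive}) gives
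\begin{equation}\label{eq:vy}
\ell(vy)=\ell(v)+\ell(y)\quad\text{for all $y\in\omega'$.}
\end{equation}
In particular, $p_1:=q_1q_2$ and $p_2:=q_2q_1$ have the same length $L$.

Let $\mc W_m$ be the set of products of $m$ factors from $\{p_1,p_2\}$. The roots $p_1\omega,p_2\omega$ are disjoint subsets of $\omega'$, and $p_1\inv(-\omega),p_2\inv(-\omega)$ are disjoint subsets of $-\omega$. By induction, (1) and (2) hold and $|\mc W_m|=2^m$. For (3), write $v=v'p_i$, note that $v\omega\subseteq v'\omega'$, and apply (\ref{eq:vy}).
\end{proof}

For each $v\in\mc W_m$ we fix a reduced word, denoted by the corresponding bold letter $\mathbf v$.

\section{Conjugating the groups $X(\delta)$}\label{section:conjugating}

\subsection{Folding galleries}

The main tool of this section is a variant of the usual folding of a gallery onto an apartment. We fold in $\mc B_-$ with root groups that fix a chamber of $\mc B_+$, and conversely.

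\begin{definition}
A chamber $d$ of $\mc B_\pm$ \emph{avoids} a root $\beta$ if, for some $x\in W$, there is a gallery from $xc_\pm$ to $d$ such that $xz\notin\beta$ for every subproduct $z$ of its type.
\end{definition}

\begin{proposition}\label{prop:fold}
Let $g\in G$ and $a,b\in W$. Assume that $gbc_-$ avoids $a\omega$ and that $g\inv ac_+$ avoids $b\omega$. Then
\[ gX(\delta)g\inv\leq X(-a\omega')\quad\text{for every root $\delta\Subset b\omega'$.} \]
\end{proposition}
\begin{proof}
Set $V^+:=\la U_\alpha\mid\alpha\in a\Psi\ra$ and $V^-:=\la U_{-\alpha}\mid\alpha\in b\Psi\ra$. By Lemma~\ref{lemma:gate},
\[ V^+\leq B_a^+\cap X(-a\omega')\qquad\text{and}\qquad V^-\leq B_b^-\cap Y(-b\omega'). \]

Let $(xc_-=d_0,\dots,d_r=gbc_-)$ be a gallery of type $(s_1,\dots,s_r)$ showing that $gbc_-$ avoids $a\omega$. We prove by induction on $i$ that the $V^+$-orbit of $d_i$ contains $xzc_-$ for some subproduct $z$ of $(s_1,\dots,s_i)$. Suppose that $ud_{i-1}=xzc_-$, where $u\in V^+$ and $z$ is a subproduct of $(s_1,\dots,s_{i-1})$. Let $\rho$ be the root that contains $a$ and exactly one of $xz$ and $xzs_i$. Both elements lie outside $a\omega$, so $\rho\in a\Psi$. The chamber $ud_i$ lies in the $s_i$-panel of $xzc_-$. By (KM4), some element of $U_\rho\leq V^+$ therefore maps it to $xzc_-$ or to $xzs_ic_-$. This completes the induction.

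We obtain $u_+\in V^+$ and $y\notin a\omega$ with $gbc_-=u_+yc_-$. Symmetrically, there are $u_-\in V^-$ and $y'\notin b\omega$ with $g\inv ac_+=u_-\inv y'c_+$. Since $u_+$ fixes $ac_+$ and $u_-$ fixes $bc_-$, the element $g_1:=u_+\inv gu_-\inv$ maps $bc_-$ to $yc_-$ and $y'c_+$ to $ac_+$. In other words,
\[ g_1\in\widetilde nB_b^-=B_y^-\widetilde n\quad\text{and}\quad g_1\in B_a^+\widetilde n',\qquad\text{where $n:=yb\inv$ and $n':=a(y')\inv$.} \]
By (KM3), we have $n=n'$, and hence $g_1\in(B_a^+\cap B_y^-)\widetilde n$. Every root containing $a$ but not $y$ belongs to $a\Psi$, so $B_a^+\cap B_y^-\leq V^+T$, again by (KM3). Therefore
\begin{equation}\label{eq:decomposition}
g\in V^+T\widetilde nV^-.
\end{equation}

The root $-nb\omega$ contains $a$, because $n\inv a=y'\notin b\omega$. It does not contain the element $nb=y$ of $-a\omega$. So it belongs to $a\Psi$, and consequently $nb\omega\subseteq-a\omega'$. Now let $\delta\Subset b\omega'$. The group $V^-$ centralizes $X(\delta)$, the elements of $T\widetilde n$ conjugate $X(\delta)$ to $X(n\delta)\leq X(-a\omega')$, and $V^+\leq X(-a\omega')$. We conclude by (\ref{eq:decomposition}).
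\end{proof}

\subsection{Proof of Theorem~\ref{thm:commute}}

We prove a slightly more precise statement.

\begin{theorem}\label{thm:chains}
There are roots $\xi_j,\eta_j$ ($j\geq0$) with $\xi_{j+1}\Subset\xi_j$ and $\eta_{j+1}\Subset\eta_j$ such that, for every $g\in G$, we have $[gX(\xi_j)g\inv,Y(\eta_j)]=1$ for all large enough $j$.
\end{theorem}
\begin{proof}
We define $a_j,b_j\in W$ inductively, starting from $a_0=b_0=1$. Let $j\geq1$ and put $C:=j+\ell(a_{j-1})+\ell(b_{j-1})$. For $u,v\in\mc W_m$, say that $u$ \emph{reaches} $v$ if there is a word $\mathbf t$ with at most $C$ letters such that $\mathbf{tu}$ has a subproduct in $v\omega$. By Lemma~\ref{lemma:count} and Lemma~\ref{lemma:semigroup}(1,3), each $u$ reaches at most
\[ (|S|+1)^C(mL+C+1)^{L+C} \]
elements of $\mc W_m$. For large $m$ this number is less than $2^{m-1}$. We can then choose $u,v\in\mc W_m$ neither of which reaches the other. Set $a_j:=a_{j-1}v$ and $b_j:=b_{j-1}u$.

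Let $g\in G$ satisfy $\dist(c_\pm,gc_\pm)\leq j$ for both signs. Then $\dist(a_{j-1}c_-,gb_{j-1}c_-)\leq C$. Hence there is a gallery from $a_{j-1}c_-$ to $gb_jc_-$ of type $\mathbf{tu}$, where $\mathbf t$ has at most $C$ letters. As $u$ does not reach $v$, the chamber $gb_jc_-$ avoids $a_j\omega$. As $v$ does not reach $u$, the chamber $g\inv a_jc_+$ likewise avoids $b_j\omega$.

Put $\eta_j:=a_j\omega$ and $\xi_j:=b_j\omega$. By Lemma~\ref{lemma:semigroup}(1), we have $\eta_{j+1}\subseteq a_j\omega'\Subset\eta_j$ and $\xi_{j+1}\subseteq b_j\omega'\Subset\xi_j$. In particular, $\eta_{j+2}\Subset a_j\omega'$ and $\xi_{j+2}\Subset b_j\omega'$. For $g$ as above, Proposition~\ref{prop:fold} gives $gX(\xi_{j+2})g\inv\leq X(-a_j\omega')$, and this last group commutes with $Y(\eta_{j+2})$.
\end{proof}

\subsection{Non-central elements}

For a suitable conjugate of a given non-central element, the two roots in Theorem~\ref{thm:chains} can be replaced by a single one.

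\begin{proposition}\label{prop:displace}
Every $g\in G\setminus Z$ has a conjugate $g'$ such that $[g'X(\delta)(g')\inv,Y(\delta)]=1$ for some root $\delta$.
\end{proposition}
\begin{proof}
The element $g$ moves some chamber of $\mc B_-$, which we may take to be $c_-$. By the Bruhat decomposition, a further conjugation by an element of $B_1^-$ arranges that $gc_-=nc_-$ with $1\neq n\in W$. By Lemma~\ref{lemma:roots}(4), there is $t\in W$ with $1\notin t\omega$ such that $n_0:=t\inv n\inv t$ satisfies $n_0\omega\subseteq-\omega$. Put $C:=2\ell(t)+\dist(c_+,gc_+)$.

Let $m\geq1$, and fix any $u\in\mc W_{2m+C+2}$. For $v\in\mc W_m$, consider the root
\[ \beta_v:=v\inv n_0v\omega\subseteq v\inv(-\omega). \]
These $2^m$ roots are pairwise disjoint by Lemma~\ref{lemma:semigroup}(2). An element of $\beta_v$ has the form $v\inv n_0y$ with $y\in v\omega$. Since $v\in\omega'$ and $n_0y\notin\omega$, formula (\ref{eq:additive}) gives
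\[ \ell(v\inv n_0y)=\ell(v)+\ell(n_0y)\geq(2m-1)L-\ell(n_0)=\ell(u)-e, \]
where $e:=(C+3)L+\ell(n_0)$ does not depend on $m$. By Lemma~\ref{lemma:count}, at most $(\ell(u)+1)^e$ of the roots $\beta_v$ contain a subproduct of $\mathbf u$. We may therefore fix $m$, $u$ and $v$ such that $\beta_v$ contains none. Set $a:=tv$ and $b:=au$.

The chamber $g\inv nac_-$ is at Weyl distance $a$ from $c_-$. By (KM5), it equals $fac_-$ for some $f\in\la U_\alpha\mid a\in\alpha,\ 1\notin\alpha\ra$. As $1\notin a\omega$, all these roots $\alpha$ lie in $a\Psi$. Thus $f$ fixes $ac_+$ and belongs to $X(-a\omega')$.

We check that Proposition~\ref{prop:fold} applies to $gf$, $a$ and $b$. First, there is a gallery of type $\mathbf u$ from $gfac_-=nac_-$ to $gfbc_-$. We have $naz\in a\omega$ if and only if $z\in\beta_v$. So $gfbc_-$ avoids $a\omega$. Secondly,
\[ \dist(ac_+,f\inv g\inv ac_+)=\dist(ac_+,g\inv ac_+)\leq2\ell(a)+\dist(c_+,gc_+)\leq2mL+C, \]
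whereas every element of $u\omega$ has length at least $(2m+C+1)L>2mL+C$. A minimal gallery starting at $ac_+$ thus shows that $(gf)\inv ac_+$ avoids $au\omega=b\omega$.

Choose $\delta\Subset b\omega'$ and put $g':=f\inv gf$. By Proposition~\ref{prop:fold}, and since $f\in X(-a\omega')$, we have $g'X(\delta)(g')\inv\leq X(-a\omega')$. This group commutes with $Y(\delta)$, because $\delta\Subset b\omega'\subseteq a\omega'$.
\end{proof}

\begin{corollary}\label{cor:normal}
A normal subgroup $K$ of $G$ that is not contained in $Z$ contains $[G,G]$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:displace}, there is a root $\delta$ such that $X(\delta)$ and $Y(\delta)$ commute modulo $K$. Let $\alpha\subseteq\delta$ be a root and choose $\gamma\Subset\alpha$. The group $U_\alpha$ lies in $Y(\delta)\cap X(-\alpha)$. Modulo $K$, it therefore commutes with both $X(\gamma)$ and $Y(\gamma)$, hence with $G$ by Lemma~\ref{lemma:seven}. Every root group is conjugate to such a $U_\alpha$ by Lemma~\ref{lemma:roots}(3). So $G/K$ is abelian.
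\end{proof}

\section{Characters of Kac--Moody groups}\label{section:characters}

Throughout this section, $\phi$ is a character of $G$, and we use the notation of \S\ref{subsection:characters}. We fix roots $\xi_j,\eta_j$ as in Theorem~\ref{thm:chains}. The next lemma plays the role that Mautner's phenomenon plays for contraction groups.

\begin{lemma}\label{lemma:mautner}
Let $\zeta\in\mc H$, and let $(\delta_j)$ be a sequence of roots such that
\[ \sup\{\|\sigma(x)\zeta-\zeta\|\mid x\in X(\delta_j)\cup Y(\delta_j)\}\to0\quad\text{as $j\to\infty$.} \]
Then $\zeta\in\CC\widehat1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:seven}, an element of a root group moves $\zeta$ by at most seven times this supremum, for every $j$. Hence $\zeta$ is fixed by $G$, and (\ref{eq:factor}) applies.
\end{proof}

\subsection{Reduction to elements with a large centralizer}

The use of Bessel's inequality in the following proof goes back to Bekka \cite{Be07}.

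\begin{proposition}\label{prop:reduction}
Assume that $\phi$ does not vanish identically on $G\setminus Z$. Then there is $h\in G\setminus Z$ that centralizes $Y(\xi_0)$ and satisfies $\phi(h)\neq0$.
\end{proposition}
\begin{proof}
For $g\in G$, consider the subgroup $C(g):=\{x\in G\mid[g,x]\in Z\}$. Let $K$ be the set of $g\in G$ such that, for every $f\in G$, the group $C(g)$ contains a finite index subgroup of $fX(\xi_j)f\inv$ for some $j$ (and hence for all larger $j$). This is a normal subgroup of $G$.

We claim that $K\leq Z$. Otherwise $K\geq[G,G]$ by Corollary~\ref{cor:normal}. As $W$ is not abelian, $K$ then contains a lift $\widetilde n$ of some $1\neq n\in W$. By Lemma~\ref{lemma:roots}(4), there is $t\in W$ with $nt\xi_0\cap t\xi_0=\varnothing$. Fix $j$. An element of $C(\widetilde n)\cap X(t\xi_j)$ lies in $X(nt\xi_j)Z$, so it fixes $yc_+$ for all $y\in t\xi_0$. Choose $1\neq x_i\in U_{-t\xi_i}\leq X(t\xi_j)$ for each $i\geq j$. If $i<i'$ and $y\in t\xi_i\setminus t\xi_{i'}$, then by (KM4) the chamber $yc_+$ is fixed by $x_{i'}$ and moved by $x_i$. So the $x_i$ lie in distinct left cosets of $C(\widetilde n)$. As $j$ was arbitrary, this contradicts $\widetilde n\in K$, and the claim follows.

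Now let $g\in G\setminus Z$ with $\phi(g)\neq0$. By the claim, after replacing $g$ by a conjugate, $C(g)\cap X(\xi_j)$ has infinite index in $X(\xi_j)$ for every $j$. By Theorem~\ref{thm:chains}, we can fix $j$ such that both $X(\xi_j)$ and $g\inv X(\xi_j)g$ commute with $Y(\eta_j)$. Choose $x_1,x_2,\ldots\in X(\xi_j)$ in distinct left cosets of $C(g)$. The unit vectors $\sigma(x_i)\widehat g$ all have inner product $\phi(g)\neq0$ with $\widehat1$. By Bessel's inequality, they are not pairwise orthogonal. Hence there is $x\in X(\xi_j)\setminus C(g)$ with
\[ 0\neq\la\sigma(x)\widehat g,\widehat g\ra=\phi(g\inv xgx\inv). \]
The element $g\inv xgx\inv$ is not central, and it centralizes $Y(\eta_j)$. By Lemma~\ref{lemma:roots}(3), one of its $N$-conjugates centralizes $Y(\xi_0)$.
\end{proof}

\subsection{Averaging over conjugates of $X(\xi_j)$}

Let $K_\phi$ be the set of all $g\in G$ such that, for every $f\in G$,
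\[ \sup\{\|\sigma(y)\widehat g-\widehat g\|\mid y\in fY(\eta_j)f\inv\}\to0\quad\text{as $j\to\infty$.} \]
The pseudometric $(g,g')\mapsto\|\widehat g-\widehat{g'}\|$ is invariant under left and right translations, so $K_\phi$ is a normal subgroup of $G$.

The projection $P$ in the next proof is modelled on the projection onto the algebra of continuous elements used by Creutz and Peterson \cite{CP24}. Here there is no ambient locally compact group, and conjugates of the groups $X(\xi_j)$ serve in place of identity neighborhoods.

\begin{proposition}\label{prop:average}
If $h\in G$ centralizes $Y(\xi_0)$ and $\phi(h)\neq0$, then $h\in K_\phi$.
\end{proposition}
\begin{proof}
For a finite set $F\subseteq G$, put
\[ H_{F,j}:=\la gX(\xi_j)g\inv\mid g\in F\ra\qquad\text{and}\qquad P_{F,j}:=P_{H_{F,j}}. \]
As $j\to\infty$, the projections $P_{F,j}$ increase to a projection $P_F$. As $F$ grows, the $P_F$ decrease to a projection $P$. Both limits hold in the strong operator topology. Since $\sigma(g)P_F\sigma(g)\inv=P_{gF}$, the projection $P$ commutes with $\sigma(G)$.

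In particular, $\zeta:=P\widehat h$ is fixed by $Y(\xi_j)$ for all $j$. It also lies in the range of $P_{\{1\}}$, so its distance to the space of $X(\xi_j)$-fixed vectors tends to $0$. By Lemma~\ref{lemma:mautner}, we have $\zeta\in\CC\widehat1$. As $\la\zeta,\widehat1\ra=\la\widehat h,P\widehat1\ra=\phi(h)$, this shows that
\[ P\widehat h=\phi(h)\widehat1. \]

Let $f\in G$ and $\epsilon>0$. Choose $F$ with $\|P_F\widehat h-\phi(h)\widehat1\|<\epsilon$, and set $\zeta_j:=\lambda(h\inv)P_{F,j}\widehat h$. Then
\begin{equation}\label{eq:close}
\|\zeta_j-\phi(h)\widehat{h\inv}\|<\epsilon\quad\text{for all large $j$.}
\end{equation}
The vector $\zeta_j$ lies in the closed convex hull of the vectors $\widehat g$, where $g=(h\inv xh)x\inv$ and $x\in H_{F,j}$. All these elements $g$ belong to $H_{F',j}$, where $F':=F\cup h\inv F$. By Theorem~\ref{thm:chains}, applied to the finitely many elements of $f\inv F'$, the group $H_{F',j}$ commutes with $fY(\eta_j)f\inv$ for large $j$. For such $j$, the vector $\zeta_j$ is thus fixed by $fY(\eta_j)f\inv$. Together with (\ref{eq:close}), this gives
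\[ \|\sigma(y)\widehat{h\inv}-\widehat{h\inv}\|\leq2\epsilon/|\phi(h)|\quad\text{for all large $j$ and all $y\in fY(\eta_j)f\inv$.} \]
Hence $h\inv\in K_\phi$, and so $h\in K_\phi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsection:proofA}

As $\lambda(G)''$ is a factor, $\lambda(Z)$ consists of scalars, so $\chi:=\phi|_Z$ is a homomorphism. If $\phi$ vanishes on $G\setminus Z$, then $\phi=\chi^0$.

Assume that it does not. By Propositions~\ref{prop:reduction} and~\ref{prop:average}, the normal subgroup $K_\phi$ is not central. It therefore contains $[G,G]$, by Corollary~\ref{cor:normal}. Put $\delta:=-\eta_0$. Choose $n\in W$ with $n\delta\subsetneq\delta$ and $1\neq x\in U_\delta$, and consider
\[ g_0:=[\widetilde n,x]\in[G,G]\cap Y(\delta). \]
By (KM4), $g_0$ moves $yc_+$ for $y\in\delta\setminus n\delta$, so $g_0\notin Z$. For $j\geq1$ we have $\eta_j\Subset\eta_0$, so $g_0$ centralizes $X(\eta_j)$. Since also $g_0\in K_\phi$, Lemma~\ref{lemma:mautner} with $\delta_j=\eta_j$ shows that $\widehat{g_0}\in\CC\widehat1$. Applying right translations, we see that $\lambda(g_0)$ is a scalar.

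The elements $g$ for which $\lambda(g)$ is scalar thus form a non-central normal subgroup, and by Corollary~\ref{cor:normal} it contains $[G,G]$. Hence $\ker\lambda\geq[G,[G,G]]$. This last group is not central, because $G$ is not nilpotent (its subquotient $W$ contains an infinite dihedral group). Using Corollary~\ref{cor:normal} once more, we find that $\lambda(G)$ is abelian. The factor $\lambda(G)''$ is then equal to $\CC$, which means that $\phi$ is a homomorphism.

It remains to see that the listed functions are characters. This is clear for homomorphisms. Given $\chi\colon Z\to S^1$, the traces that restrict to $\chi$ on $Z$ form a closed face of the set of all traces, and this face contains $\chi^0$. By the above, each of its extreme points is a homomorphism or equals $\chi^0$. Since $\chi^0$ is not identically $1$ on $[G,G]$, it does not lie in the closed convex hull of the homomorphisms. By the Krein--Milman theorem, $\chi^0$ is an extreme point. \qed

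\subsection{Proof of Corollaries~\ref{cor:superrigidity} and~\ref{cor:IRS}}

Assume that $G$ is perfect. Then $\Lambda=G/Z$ is an infinite simple group by Corollary~\ref{cor:normal}. By Theorem~\ref{thm:main}, its only characters are the constant function $1$ and the indicator function $\mathbf 1_{\{1\}}$.

Let $\pi$ and $M$ be as in Corollary~\ref{cor:superrigidity}, and let $\tau$ be the tracial state of $M$. Then $\tau\circ\pi$ is a character. It is not constant, because $\tau$ is faithful and $M\neq\CC$. Hence $\tau\circ\pi=\mathbf 1_{\{1\}}$. So $\pi(\Lambda)$ is an orthonormal basis of $L^2(M,\tau)$, indexed by $\Lambda$, and the resulting unitary $\ell^2(\Lambda)\to L^2(M,\tau)$ conjugates $L(\Lambda)$ onto $M$. This proves Corollary~\ref{cor:superrigidity}.

For Corollary~\ref{cor:IRS} we argue as in \cite{DM14} and \cite{PT16}. Let $\Lambda$ act on $(\Omega,\mathbf P)$ preserving the measure. If almost every point is fixed by $\Lambda$, we are done. Otherwise, we remove these points and rescale the measure. All orbits are then infinite, as $\Lambda$ is infinite and simple. Let $\mc R\subseteq\Omega\times\Omega$ be the orbit equivalence relation with its standard measure, and let $\Lambda$ act on the first coordinate. The indicator function of the diagonal is a unit vector in $L^2(\mc R)$, and its matrix coefficient is the trace
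\[ \psi(g)=\mathbf P(\{p\in\Omega\mid gp=p\}). \]
By the Krein--Milman theorem, $\psi=c+(1-c)\mathbf 1_{\{1\}}$ for some $c\in[0,1]$. If $c>0$, then $L^2(\mc R)$ contains a nonzero invariant function. For almost every value of the second coordinate, such a function is constant and square summable on an infinite orbit, which is impossible. So $c=0$. As $\Lambda$ is countable, almost every stabilizer is trivial. The last assertion follows because every invariant random subgroup is the distribution of the stabilizers of a probability measure preserving action (see \cite{AGV14}). \qed

\end{document}
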